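# Collapsing $G_2$-manifolds: the type IIA limit and nilpotent ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact manifolds with holonomy $G_2$ that collapse along circles to a Calabi–Yau threefold modulo an antiholomorphic involution. Taub–NUT and Atiyah–Hitchin spaces bubble off along disjoint special Lagrangians. We also show that one of the incomplete nilmanifold metrics studied by Chiossi and Fino is the end of a complete $G_2$-manifold, and is the limiting geometry of compact $G_2$-manifolds collapsing to an interval. The main tool is an extension of Joyce's perturbation theorem to collapsing families.

## 1. Introduction

Chiossi and Fino [CF] classified a family of conformally parallel $G_2$-structures on solvable groups. These give Ricci-flat metrics foliated by nilmanifolds, several of which had appeared as domain walls in [GLPS]. The non-flat ones are complete in only one direction.

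Throughout, $(i,j,k)$ runs over cyclic permutations of $(1,2,3)$. Let $N$ be the nilpotent group with invariant coframe $e^i,f^i$ satisfying $de^i=0$ and $df^i=-e^{jk}$. On $(0,\infty)\times N$ put
$$\varphi_N=s^3e^{123}-s^2\sum e^i\wedge ds\wedge f^i-\sum e^i\wedge f^{jk},\qquad g_N=s^3ds^2+s^2\sum(e^i)^2+s^{-1}\sum(f^i)^2 .$$
This is the metric of [CF, §5.7]. It has holonomy $G_2$, and its homotheties act transitively. We write $\rho=\frac25s^{5/2}$ for arclength.

The four-dimensional picture is well understood. The Heisenberg analogue of $g_N$ is the end of the Tian–Yau spaces, and it governs the collapse of K3 surfaces to an interval [HSVZ]. K3 surfaces also collapse along circles to $T^3/\mathbb Z_2$, with ALF bubbles [F]. We prove $G_2$ versions of all three statements.

### Previous results

Circle collapse of compact $G_2$-manifolds is the geometric form of the duality between M-theory and type IIA string theory with O6-planes and D6-branes [Se, KM].

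Foscolo, Haskins and Nordström proved circle collapse over noncompact asymptotically conical threefolds, with no degenerate fibres [FHN1]. They deferred the case of singularities along special Lagrangians. Their 2026 paper [FHN2] leaves the bubbling of an Atiyah–Hitchin fibration to future work, even in a noncompact cohomogeneity one example. Li [Li] proposed a formal picture of iterated collapse.

The Joyce–Karigiannis resolutions of $(S^1\times Y)/\mathbb Z_2$ [JK, CPS] can be made to collapse by a diagonal argument. The circle bundle is then flat and carries no charge.

The known complete $G_2$-metrics include asymptotically conical, locally conical and cylindrical ones; see [FHN2, KN]. I know of none with a nilpotent, non-flat model at infinity, or with a non-integral volume growth exponent.

### New results

For $q=1,-2,-4$, let $X_q$ be, respectively, Taub–NUT space, the simply connected Atiyah–Hitchin manifold, and its free $\mathbb Z_2$-quotient. Let $P_q\to\mathbb R^3\setminus0$ be the circle bundle of degree $q$. The end of $X_1$ is $P_1$. For $q<0$ the end of $X_q$ is $P_q/\iota$, where $\iota$ covers $x\mapsto-x$ and reverses the circle action.

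Let $(Y,\omega,\Omega=\psi^++i\psi^-)$ be a compact connected Calabi–Yau threefold with $b_1(Y)=0$. Let $\tau$ be an involution with fixed points such that $\tau^*\omega=-\omega$ and $\tau^*\Omega=\bar\Omega$. Let $L=\bigsqcup L_\nu$ be a disjoint union of connected compact submanifolds calibrated by $\psi^+$, consisting of

- the components of $\operatorname{Fix}\tau$, each with a charge $q_\nu\in\{-2,-4\}$;
- finitely many pairs exchanged by $\tau$, with charge $q_\nu=1$.

Put $D=\sum q_\nu L_\nu$. We impose two conditions.

**(T)** $[D]=0$ in $H_3(Y;\mathbb R)$.

Let $\delta_D$ be the 3-form current dual to $D$ and $G$ the Green operator. Set $w=2\pi G\delta_D$ and $F=d^*w$.

**(I)** There is a circle bundle $P\to Y\setminus L$ with curvature class $[F]$. It has an involution $\tilde\tau$ covering $\tau$ and reversing the circle action. Near each fixed component, $(P,\tilde\tau)\cong L_\nu\times(P_{q_\nu},\iota)$.

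These are tadpole cancellation and flux quantisation. The latter is an equivariant form of Hitchin's linear equivalence of special Lagrangians [H]. By averaging, $P$ has a connection $\theta$ with $d\theta=F$ and $\tilde\tau^*\theta=-\theta$.

**Theorem A.** *Assume (T) and (I). Let $M$ be the compact manifold obtained from $P/\tilde\tau$ by filling in an $X_{q_\nu}$-bundle over each component of $L/\tau$. For all small $\varepsilon>0$, $M$ has a torsion-free $G_2$-structure $\tilde\varphi_\varepsilon$, with metric $g_\varepsilon$, such that as $\varepsilon\to0$:*

1. *$(M,g_\varepsilon)\to Y/\tau$ in the Gromov–Hausdorff sense.*
2. *Over compact subsets of $Y\setminus L$, $\tilde\varphi_\varepsilon=\varepsilon\theta\wedge\omega+\psi^++O(\varepsilon)$ with all derivatives. In particular the curvature is bounded there.*
3. *Along $L_\nu$, the metrics $\varepsilon^{-2}g_\varepsilon$ converge smoothly to $\mathbb R^3\times X_{q_\nu}$.*

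*If $\pi_1(Y)$ is finite, the holonomy is exactly $G_2$.*

**Corollary.** *If $\operatorname{Fix}\tau$ has a nowhere vanishing harmonic 1-form, then data satisfying (T) and (I) exist.*

Chiu, Platt and Spicer [CPS] construct simply connected threefolds with holonomy $SU(3)$ and an involution $\tau$ whose fixed locus has such a form. So Theorem A applies to all their examples.

**Theorem B.** *There is a complete simply connected manifold $(M,\tilde\varphi)$ with holonomy $G_2$ and a single end $(s_0,\infty)\times\Sigma$, where $\Sigma$ is a free $\mathbb Z_2^2$-quotient of a compact nilmanifold of $N$, such that*
$$|\nabla^n(\tilde\varphi-\varphi_N)|=O(\rho^{-4/5-n})\qquad\text{for all }n\ge0 .$$
*Balls of radius $R$ have volume comparable to $R^{8/5}$ as $R\to\infty$.*

**Theorem C.** *There are compact simply connected manifolds with holonomy $G_2$ that collapse to $[-1,1]$, with bounded curvature away from $\{-1,0,1\}$. Over each of the two open subintervals the fibre is $\Sigma$, and the metrics on the universal covers converge locally smoothly to $g_N|_{\{0<\rho<1\}}$.*

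We do not treat intersecting special Lagrangians or the other two holonomy $G_2$ metrics of [CF]. We do not claim new diffeomorphism types of compact $G_2$-manifolds.

### Method

Joyce's theorem [J, Theorem 11.6.1] requires the error to be small in $L^2$ at the scale of the injectivity radius. In Theorem A, our bound for that norm is of order $\varepsilon^{-1}$.

However, at every scale between $\varepsilon$ and a fixed constant, the manifold is close to a product with $\mathbb R^3$. Harmonic forms on a product cannot concentrate in the Euclidean directions. This gains almost a factor $\varepsilon^{3/2}$, which is enough. No spectral gap and no Fredholm theory on the bubbles is needed.

## 2. A perturbation theorem

For a positive 3-form $\varphi$ write $\Theta(\varphi)=*_\varphi\varphi$. Let $\varphi$ be closed and positive on $M^7$, with complete metric $g$. Let $\xi$ be a closed 4-form and put $E=\xi-\Theta(\varphi)$.

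Suppose that for each $p\in M$ we have scales $0<2a_p\le b_p$ and an integer $1\le k_p\le6$ satisfying the following.

**(H1)** The injectivity radius at $p$ is at least $a_p$. On $B(p,a_p)$ we have $|\nabla\varphi|\le a_p^{-1}$, $|\nabla^n\mathrm{Rm}|\le a_p^{-2-n}$ for $n\le2$, and $\frac12\le a_{p'}/a_p\le2$.

**(H2)** There is a complete pointed Riemannian manifold $(X,o)$, depending on $p$, and an open embedding $B^{k_p}(b_p)\times B^X(o,b_p)\to M$ taking $(0,o)$ to $p$. Under it, $g$ differs from the product metric by at most $\delta$ in $C^0$.

Let $Z_p(t)$ be the image of the product of the balls of radius $t$. Put
$$\mu_p(t)=a_p^{-7}(a_p/t)^{k_p-1/2},\qquad \mu=\sup_p\mu_p(b_p),$$
and assume $\mu<\infty$. Define
$$\|u\|=\|u\|_{C^{1/2}}+\sup_p\sup_{a_p\le t\le b_p}\mu_p(t)^{1/2}\|u\|_{L^2(Z_p(t))}+\mu^{1/2}\|u\|_{L^2(M)} .$$
The Hölder norm is the scale-invariant one, taken at scale $a_p$ near $p$.

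**Theorem 2.1.** *There are universal constants $\delta,C>0$ with the following property. If (H1) and (H2) hold and $\|E\|\le\delta$, then there is a smooth 3-form $\chi$ such that $\varphi+\chi$ is torsion-free and*
$$\|\chi\|\le C\|E\|,\qquad\|\chi\|_{L^2}\le2\|E\|_{L^2}.$$

Let $\Pi$ be the $L^2$-orthogonal projection onto the closure of $d\Omega^2_c(M)$.

**Lemma 2.2.** *For $\delta$ small, $\|\Pi u\|\le C\|u\|$ with $C$ universal.*

*Proof.* First let $\chi_0$ be closed and coclosed on $Z(t)=Z_p(t)$ for the product metric. Let $y_1,\dots,y_k$ be the Euclidean coordinates. Since $\Delta=\Delta_X-\sum\partial_{y_i}^2$ and $\Delta_X\geq0$, any cutoff function $\zeta$ satisfies
$$\sum\|\partial_{y_i}(\zeta\chi_0)\|_{L^2}^2\le\|(d+d^*)(\zeta\chi_0)\|_{L^2}^2=\||d\zeta|\chi_0\|_{L^2}^2 .$$
The forms $\partial_{y_i}\chi_0$ are again closed and coclosed. Iterating gives
$$\|\partial_y^n\chi_0\|_{L^2(Z(t/2))}\le C_nt^{-n}\|\chi_0\|_{L^2(Z(t))}.$$
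Apply the Sobolev inequality in $y$, with values in the Hilbert space of $L^2$ forms on $B^X(o,t/2)$. For $\kappa\le\frac12$ we obtain
$$\|\chi_0\|_{L^2(Z(\kappa t))}\le C\kappa^{k/2}\|\chi_0\|_{L^2(Z(t))},\tag{2.1}$$
with $C$ independent of $X$.

Now let $\chi=\Pi u$. We use Campanato's comparison method [Gi]. Let $\chi_1$ be the orthogonal projection of $\chi|_{Z(t)}$ onto the closure of $d\Omega_c^2(Z(t))$, taken in the product metric. Then (2.1) applies to $\chi_0=\chi-\chi_1$.

By the definition of $\Pi$, $\langle\chi,\chi_1\rangle_g=\langle u,\chi_1\rangle_g$. Comparing the two metrics gives
$$\|\chi_1\|_{L^2}\le C\|u\|_{L^2(Z(t))}+C\delta\|\chi\|_{L^2(Z(t))}.$$
Hence
$$\|\chi\|_{L^2(Z(\kappa t))}\le C_0(\kappa^{k/2}+\delta)\|\chi\|_{L^2(Z(t))}+C_0\|u\|_{L^2(Z(t))}.$$

Fix $\kappa$ with $C_0\kappa^{1/4}\le\frac14$, and require $\delta\le\kappa^3$. Then $A(t)=\mu_p(t)^{1/2}\|\chi\|_{L^2(Z(t))}$ satisfies
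$$A(\kappa t)\le\tfrac12A(t)+C\|u\|\qquad(a_p\le t\le b_p).$$
Since $\|\chi\|_{L^2}\le\|u\|_{L^2}$, we have $A\le C\|u\|$ on $[\kappa b_p,b_p]$. By iteration the same holds on $[a_p,b_p]$.

Finally, $(d+d^*)\chi=d^*u$. By (H1) and the interior Schauder estimate, the Hölder norm of $\chi$ near $p$ is at most $C(\|u\|_{C^{1/2}}+A(2a_p))$. ∎

*Proof of Theorem 2.1.* The nonlinear step adapts [J, Theorem 10.3.7]. Recall that $D\Theta(\chi)=*(\frac43\pi_1+\pi_7-\pi_{27})\chi$. Define a function $f$ and a 1-form $\alpha$, both linear in $\chi$, by
$$f\varphi=\tfrac73\pi_1\chi,\qquad\alpha\wedge\varphi=2*\pi_7\chi .$$
Write $\tilde\varphi=\varphi+\chi$ and $\tilde\Theta=\Theta(\tilde\varphi)$. Then
$$(1-f)\tilde\Theta-\alpha\wedge\tilde\varphi=\Theta(\varphi)-*\chi+Q(\chi),\tag{2.2}$$
where $Q$ is a universal smooth pointwise map vanishing to second order. For small arguments,
$$\|Q(\chi)-Q(\chi')\|\le C(\|\chi\|+\|\chi'\|)\|\chi-\chi'\|.$$

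By Lemma 2.2 and the contraction principle, the equation $\chi=\Pi*(Q(\chi)-E)$ has a solution with the stated bounds. It satisfies
$$d\chi=0,\qquad d(*\chi-Q(\chi)+E)=0.\tag{2.3}$$
Locally write $\chi=d\eta$ with $d^*\eta=0$. Then $\eta\in C^{1,1/2}$ solves a strongly elliptic quasilinear system in divergence form, so $\chi$ is smooth.

By (2.3) and $d\xi=0$, the form (2.2) is closed. With $\beta=d\alpha$ this reads
$$(1-f)\,d\tilde\Theta=df\wedge\tilde\Theta+\beta\wedge\tilde\varphi .$$
From now on, types and norms refer to $\tilde\varphi$. Since $\tilde\varphi$ is closed, $d\tilde\Theta$ lies in $\Lambda^5_{14}$ [B]. Therefore $df\wedge\tilde\Theta=-\beta_7\wedge\tilde\varphi$, and in particular $|df|\le C|\beta|$.

Up to sign, $\beta^2\wedge\tilde\varphi$ equals $(2|\beta_7|^2-|\beta_{14}|^2)\mathrm{vol}$, and $df\wedge\beta\wedge\tilde\Theta$ equals $2|\beta_7|^2\mathrm{vol}$. So for universal constants $c_1,c_2$,
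$$|\beta|^2\mathrm{vol}=d\big(c_1\alpha\wedge\beta\wedge\tilde\varphi+c_2f\beta\wedge\xi\big)+c_2\,df\wedge\beta\wedge(\tilde\Theta-\xi).$$
The last term is at most $C\delta|\beta|^2$ and can be absorbed. Multiplying by $\zeta^2$ and integrating gives
$$\|\zeta\beta\|_{L^2}\le C\sup|d\zeta|\,\|\chi\|_{L^2}.$$
By completeness $\beta=0$. Hence $df=0$ and $d\tilde\Theta=0$. ∎

We will also use the standard interior estimates for (2.3). Suppose that on a unit ball $\varphi$ is uniformly positive, $\varphi$ and $E$ are bounded in $C^\infty$, and $\sup|\chi|$ is small. Then (2.3) is a small perturbation of $d+d^*$, and
$$\|\chi\|_{C^n(B_{1/2})}\le C_n\big(\|\chi\|_{L^2(B_1)}+\|E\|_{C^{n+1}(B_1)}\big).\tag{2.4}$$

## 3. Filling in ALF bundles

Put $\ell=(\log\varepsilon)^2$. We write $A\lesssim B$ if $A\le C\ell^CB$ with $C$ independent of $\varepsilon$. Pointwise bounds of this kind on forms include all scaled derivatives $(\varepsilon\nabla)^n$.

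On $\mathbb R^3\setminus0$ let $r=|x|$, $h_0=q/2r$ and $F_0=-*dh_0$. Let $\theta_0$ be the standard connection on $P_q$, with curvature $F_0$. With $\vartheta_0=\varepsilon\theta_0$ and $V_0=1+\varepsilon h_0$, the Gibbons–Hawking triple is
$$\omega_i^0=\vartheta_0\wedge dx_i+V_0\,dx_{jk}.$$
We use the following classical facts; see [AH] and [SS, §1].

- Suitably scaled, the hyperkähler triple $\omega_i$ of $X_q$ equals $\omega_i^0$ if $q=1$. If $q<0$, it differs from $\omega_i^0$ by terms that decay exponentially in $r/\varepsilon$, with all derivatives.
- The group $SU(2)$ acts isometrically on $X_q$ and rotates the triple.

By Cartan's formula, the second fact gives $\omega_i=d\lambda_i$ with $\lambda_i=\pm K_j\lrcorner\,\omega_k$, where the $K_j$ generate the rotations. On $r\le2\varepsilon\ell$ we have $|\lambda_i|\lesssim\varepsilon$. Here $r$ is extended over the core of $X_q$ as a nonnegative function of size $O(\varepsilon)$.

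In this section $L$ is a connected closed oriented Riemannian 3-manifold, with an oriented orthonormal coframe $e^i$. If $q<0$, let $\mathcal X=L\times X_q$ and $\mathcal P=L\times P_q$.

If $q=1$, we allow both products to be twisted, through the triholomorphic circle action, by a fixed circle bundle with connection on $L$. The invariant forms $\theta_0,\omega_i,\lambda_i$ extend to the total space using this connection. Then $d\theta_0-F_0$ is pulled back from $L$, and $|d\lambda_i-\omega_i|\lesssim\varepsilon^2$ on $r\le2\varepsilon\ell$.

Set
$$\varphi_X=e^{123}-\sum e^i\wedge\omega_i,\qquad \xi_X=\Theta(\varphi_X)=\tfrac12\omega_1^2-\sum e^{jk}\wedge\omega_i .$$
Define $\varphi_0,\xi_0$ on all of $\mathcal P$ by the same formulas with $\omega_i^0$.

For a circle-invariant form, $O(\cdot)$ bounds its coefficients in the coframe $e^i,dx_i,\vartheta_0$. It also bounds their iterated derivatives along vector fields on $L$ and along the fields $r\partial_{x_i}$.

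**Lemma 3.1.** *Let $\varphi',\xi'$ be closed circle-invariant forms on $\mathcal P$ over $0<r<r_0<\frac12$, also $\iota$-invariant if $q<0$. Suppose that, uniformly in $\varepsilon$,*
$$\varphi'-\varphi_0,\ \ \xi'-\xi_0=O\big((r+\varepsilon|\log r|)(1+\varepsilon/r)\big).\tag{3.1}$$
*Then there are closed forms $\varphi,\xi$ on $\{r<r_0\}\subset\mathcal X$ that equal $\varphi',\xi'$ for $r\ge2\varepsilon\ell$ and satisfy*
$$|\varphi-\varphi_X|+|\xi-\xi_X|\lesssim\varepsilon\qquad\text{for }r\le2\varepsilon\ell .$$

*Proof.* The closed forms
$$\varphi_{\rm in}=e^{123}+d\sum e^i\wedge\lambda_i,\qquad\xi_{\rm in}=\tfrac12(d\lambda_1)^2-d\sum e^{jk}\wedge\lambda_i$$
differ from $\varphi_X,\xi_X$ by $\lesssim\varepsilon$ on $r\le2\varepsilon\ell$.

Divide $x$ by $\varepsilon\ell$. This identifies the region $\varepsilon\ell\le r\le2\varepsilon\ell$ with $L\times A$, where $A=S\times[1,2]$ and $S$ is a finite quotient of $S^3$. In the twisted case the $S^3$-bundle is the sphere bundle of two copies of a line bundle. It has $w_2=0$, so it is trivial, and we fix a trivialisation.

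Say that a form on $L\times A$ has *size* $e$ if its component of degree $j$ along $A$ is $\lesssim e\varepsilon^j$ in every $C^n$ norm of a fixed metric. Such a form is $\lesssim e$ in the metric of $\varphi_X$. By (3.1) and the exponential asymptotics, both closed forms $\beta=\varphi'-\varphi_{\rm in}$ and $\beta=\xi'-\xi_{\rm in}$ have size $\varepsilon$.

Integration along $[1,2]$, together with $d^*G$ on $S\times\{1\}$, gives a fixed chain homotopy $K$ on $A$. It joins the identity to the projection onto the span of $1$ and the normalised volume form $\nu$ of $S$. Applying it fibrewise,
$$\beta=dK\beta+\beta_0+\beta_3\wedge\nu .$$
Here $K\beta$ has size $\varepsilon^2$, and $\beta_0$ is a closed form on $L$ of size $\varepsilon$. Up to sign, $\beta_3$ is the fibre integral of $\beta$ over $S$.

We compute $\beta_3$. By Stokes' theorem the fibre integrals of $\varphi_{\rm in}$ and $\xi_{\rm in}$ vanish. For $\xi_{\rm in}$ this uses that the enclosed fibre volume is constant on $L$.

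Write $\varphi'=\vartheta_0\wedge\varpi+(\text{basic})$ and $\xi'=\vartheta_0\wedge\psi+(\text{basic})$. The forms $\varpi$ and $\psi$ are closed, and they are $O(|\log r|/r)$ as $r\to0$. Stokes' theorem gives
$$\int_{r=\varepsilon\ell}\varpi=0,\qquad\int_{r=\varepsilon\ell}\psi=\pm\,d_L\int_{r\le\varepsilon\ell}\psi .$$
By (3.1), the last integral is a constant plus a function $\lesssim\varepsilon^4$ in every $C^n(L)$. So $\beta_3=0$ for the 3-form. For the 4-form, $\beta_3=df$ with $f\lesssim\varepsilon^5$, so $f\nu$ has size $\varepsilon^2$.

In both cases $\beta=\beta_0+d\eta$ with $\eta$ of size $\varepsilon^2$. Let $\zeta$ be a fixed function on $[1,2]$, equal to $0$ near $1$ and to $1$ near $2$. Adding $\beta_0+d(\zeta\eta)$ to the inner form gives the result. ∎

If $L$ is a flat torus and there is no twisting, this construction commutes with translations of $L$.

## 4. Proof of Theorem A

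### Step 1. The linearised solution

By (T), $\Delta w=2\pi\delta_D$ and $w$ is an exact current. Hence $dF=2\pi\delta_D$. Both $w$ and $F$ are odd under $\tau$.

Since $L$ is special Lagrangian, $\delta_D\wedge\omega=0$ and $\delta_D\wedge\psi^-=0$. Parallel projections commute with $\Delta$, so $w\wedge\omega=0$ and $w\wedge\psi^-=0$. With $h=*(w\wedge\psi^+)$ we therefore have
$$w=-\tfrac14h\psi^-+w_{12},$$
where $w_{12}$ is primitive of type $(2,1)+(1,2)$. We claim that on $Y\setminus L$,
$$F\wedge\omega+dh\wedge\psi^+=d*w,\qquad F\wedge\psi^-=\tfrac12dh\wedge\omega^2.\tag{4.1}$$

First, $\Lambda F=d^*\Lambda w=0$. Next, the Kähler identities and $dw=0$ give
$$\bar\partial^*w^{2,1}=-i\Lambda\partial w^{2,1}=i\Lambda\bar\partial w^{3,0}=\partial^*w^{3,0}.$$
So $F^{2,0}=2\partial^*w^{3,0}$ is a universal linear function of $dh$.

Now $d*w=-*F$, and primitive $(1,1)$-forms satisfy $*\gamma=-\gamma\wedge\omega$. Thus $F^{1,1}$ drops out of (4.1), and both identities become universal $SU(3)$-equivariant linear equations in $dh$. It suffices to check them at one point of one example where $dh\neq0$.

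Take $\mathbb C^3$ with coordinates $y_i+\sqrt{-1}\,x_i$, and let $w=h_0\,dx_{123}$. Then $F=F_0$, $h=h_0$, and
$$\varphi_0=\vartheta_0\wedge\omega+(1+\varepsilon h)\psi^+-\varepsilon*w,\qquad\xi_0=\tfrac12(1+\varepsilon h)\omega^2-\vartheta_0\wedge(\psi^--\varepsilon w).\tag{4.2}$$
Here (4.1) says that these Gibbons–Hawking forms are closed, which they are.

### Step 2. Behaviour near $L$

Use Fermi coordinates $(y,x)\in L_\nu\times B^3$ given by the normal frame $Je_i$. The $SU(3)$-structure agrees with the flat one in the coframe $e^i,dx_i$ up to $O(r)$. We claim that
$$w=u/r+v,\qquad u,v\text{ smooth},\qquad u=\tfrac q2dx_{123}\text{ at }x=0.\tag{4.3}$$

For smooth $u$,
$$r^3\Delta(u/r)=r^2\Delta u+2\nabla_{r\partial_r}u+\gamma u,$$
where the function $\gamma=r^3\Delta(1/r)$ is smooth and vanishes on $L_\nu$. Consider a Taylor term $r^{2j}H_l(x)$, with $H_l$ harmonic of degree $l$. Up to terms of higher degree, the right side multiplies it by $-2(2j-1)(j+l)$. This is nonzero unless $j=l=0$.

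By Borel's lemma we can therefore choose $u$, with the given value at $x=0$, so that the right side vanishes to infinite order. Green's formula then shows that $\Delta(u/r)-2\pi q\delta_{L_\nu}$ is smooth. Elliptic regularity gives (4.3). In particular,
$$w=h_0dx_{123}+O(1),\qquad h=h_0+O(1),\qquad F=F_0+O(1/r).$$

Near $L_\nu$ we have $P\cong\mathcal P$. For $q<0$ this is (I). For $q=1$ it holds for a suitable twist, by the Künneth formula.

Put $a=\theta-\theta_0$, so that $da=O(1/r)$. On each fibre $B^3\setminus0$, radial integration from $0$ gives an $O(1)$ primitive of $da$. The fibres are simply connected, so after a gauge transformation this primitive is the vertical part of $a$. The gauge transformation can be taken equivariant.

The mixed component of $da$ now shows that the $x$-derivatives of the horizontal part of $a$ are $O(1/r)$. Hence
$$\theta-\theta_0=O(|\log r|).\tag{4.4}$$

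### Step 3. The quadratic term

The form $w$ is exact on $Y\setminus L$, so $\int_{L_\nu\times\{x\}}w=0$. Average over $\pm x$ and let $x\to0$. By (4.3), $\int_{L_\nu}v=0$. On a fixed component, oddness of $w$ shows in the same way that the pullback of $v$ vanishes.

If $Z\lrcorner\,\omega=dH$, then $d(Z\lrcorner\,\psi^-)$ pulls back to $(\Delta_LH)\mathrm{vol}_L$ on $L$. Choose a smooth odd function $H$ on $Y$ with $(\Delta_LH)\mathrm{vol}_L=v|_L$, and put
$$\hat w=w-d(Z\lrcorner\,\psi^-).$$
The purely horizontal part of $\hat w$ is then $\big(\sum c_i(y)x_i/r+O(r)\big)\mathrm{vol}_L$ for some smooth functions $c_i$.

We claim that there is a $\tau$-invariant 4-form $\sigma$ on $Y\setminus L$ with
$$d\sigma=F\wedge\hat w,\qquad\sigma=O(1/r).\tag{4.5}$$
Near $L_\nu$ write
$$F\wedge\hat w=\sum c_i\,\mathrm{vol}_L\wedge\frac{x_i}rF_0+\beta .$$
Each $(x_i/r)F_0$ is pulled back from an exact form on $S^2$. So the first term has an $O(1/r)$ primitive.

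The form $\beta$ is closed. Since $F_0\wedge dx_{123}=0$, its component with three $dx$'s is $O(r^{-2})$. Its component with two $dx$'s is $O(r^{-1})$. Let $m_t(y,x)=(y,tx)$. Then $m_t^*\beta=O(t)$, and
$$\int_0^1m_t^*(r\partial_r\lrcorner\,\beta)\,\frac{dt}t$$
is an $O(1/r)$ primitive of $\beta$.

Cut off these local primitives and subtract their differentials from $F\wedge\hat w$. What remains is a smooth closed 5-form on $Y$. It is exact because $b_5(Y)=0$. Averaging over $\tau$ gives (4.5).

### Step 4. The approximate solution

Put $\vartheta=\varepsilon\theta$ and
$$\begin{aligned}\varphi'&=\vartheta\wedge\omega+(1+\varepsilon h)\psi^+-\varepsilon*w+\varepsilon\,d(Z\lrcorner\,\psi^+),\\ \xi'&=\tfrac12(1+\varepsilon h)\omega^2-\vartheta\wedge(\psi^--\varepsilon\hat w)-\varepsilon^2\sigma .\end{aligned}$$
These forms are $\tilde\tau$-invariant. They are closed by (4.1) and (4.5), and they satisfy (3.1) by (4.2)–(4.5). Lemma 3.1 gives closed forms $\varphi,\xi$ on $M$.

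Extend $r$ positively over the rest of $M$. We claim that
$$|E|=|\xi-\Theta(\varphi)|\lesssim\frac{\varepsilon^2}{r+\varepsilon}.\tag{4.6}$$
For $r\le2\varepsilon\ell$ this follows from Lemma 3.1.

Elsewhere, expand $\Theta$ about $\vartheta\wedge\omega+\psi^+$, where its value is $\frac12\omega^2-\vartheta\wedge\psi^-$. We have $h\psi^+-*w=\frac34h\psi^+-*w_{12}$, and $D\Theta$ acts by
$$\tfrac34h\psi^+\mapsto\tfrac12h\omega^2-\tfrac14h\,\vartheta\wedge\psi^-,\qquad-*w_{12}\mapsto\vartheta\wedge w_{12},\qquad\mathcal L_Z\psi^+\mapsto-\vartheta\wedge\mathcal L_Z\psi^- .$$
The first formula comes from rescaling the coframe. The second holds because $*w_{12}\in\Lambda^3_{27}$. The third holds because the flow of $Z$ preserves $\omega$.

Thus $\xi'+\varepsilon^2\sigma$ is exactly the first-order Taylor polynomial of $\Theta(\varphi')$. Away from $L$ the remainder is $O(\varepsilon^2)$.

Near $L$, work in a smooth $SU(3)$-coframe. The perturbation is the Gibbons–Hawking one from (4.2), of size $\varepsilon/r$, plus $O(\varepsilon)$. The Taylor remainder vanishes on the Gibbons–Hawking perturbation, because $\Theta(\varphi_0)=\xi_0$. So the remainder is $O(\varepsilon\cdot\varepsilon/r)$. This proves (4.6).

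### Step 5. Perturbation

Take $k_p=3$, $a_p=c\varepsilon$ and $b_p=b$, with $c$ and $b$ small constants. At scale $\varepsilon$, $\varphi$ is smoothly close to $\mathbb R^3\times X_q$ or to $\mathbb R^6\times S^1$. This gives (H1).

If $r(p)\le4b$, the metric within distance $2b$ of $p$ is $(O(b)+o(1))$-close to $\mathbb R^3\times X_q$. Otherwise it is equally close to $\mathbb R^6\times S^1$. So (H2) holds once $b$, and then $\varepsilon$, are small.

The circles have length $O(\varepsilon)$ and $L$ has codimension three in $Y$. Hence (4.6) gives
$$\int_{Z_p(t)}|E|^2\lesssim\varepsilon^5t^4,\qquad\int_M|E|^2\lesssim\varepsilon^5 .$$
Since $\mu_p(t)=C\varepsilon^{-9/2}t^{-5/2}$, we obtain $\|E\|\lesssim\varepsilon^{1/4}$. Theorem 2.1 gives a torsion-free structure $\tilde\varphi_\varepsilon=\varphi+\chi$ with $\sup|\chi|\lesssim\varepsilon^{1/4}$.

This proves statement 1. Statement 3 follows from (2.4) at scale $\varepsilon$. For statement 2, unwrap the circle over a fixed ball in $Y\setminus L$. On a ball of fixed size in this cover,
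$$\|\chi\|^2_{L^2}\le C\varepsilon^{-1}\|\chi\|^2_{L^2(M)}\lesssim\varepsilon^4 .$$
So (2.4) gives $\|\chi\|_{C^n}\lesssim\varepsilon^2$ there.

Finally, suppose $\pi_1(Y)$ is finite. We have $\pi_1(Y\setminus L)=\pi_1(Y)$, and the circle fibre has finite order in $\pi_1(P)$ because $q_\nu\ne0$. So $\pi_1(P/\tilde\tau)$ is finite, and it surjects onto $\pi_1(M)$. A compact torsion-free $G_2$-manifold with finite fundamental group has holonomy $G_2$ [J, Proposition 10.2.2]. ∎

### Proof of the Corollary

The bundle $P_{-2}$ is pulled back from the unit tangent bundle of $S^2$, and $\iota$ is the differential of the antipodal map. The eastward unit vector field is a section away from the poles. Thus:

$(*)$ *$P_{-2}$ is $SO(3)$-equivariant. Off an axis it is trivial, equivariantly for $\iota$ and for rotations about that axis.*

Let $O=\operatorname{Fix}\tau$ and let $\alpha$ be the harmonic form. By McLean's theorem [M], for small $s$ there is a unique small special Lagrangian normal graph $O_s$ with harmonic part $s\alpha$. By uniqueness, $\tau O_s=O_{-s}$. Since $\alpha$ has no zeros, these graphs sweep out an embedded $O\times[-s_1,s_1]$.

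Put $D=O_{s_1}+O_{-s_1}-2O$. It bounds the $\tau$-invariant chain $C$ formed by the two halves of this cylinder. So (T) holds.

Identify a neighbourhood of $O$ equivariantly with the bundle $\mathbb R\oplus\ker\alpha$, so that $C$ lies along the first axis. On the slab $|s|<s_1$ take the fibrewise bundle $P_{-2}$. Glue it by $(*)$ to the trivial bundle on $Y\setminus C$.

This gives $(P,\tilde\tau)$ with curvature class $2\pi[\delta_C]$, where the sign is fixed by $d\delta_C=\delta_D$. It is a product near $O$, because the normal bundle of $O$ is trivial and $P_{-2}$ is $SO(3)$-equivariant.

It remains to show that the closed current $F-2\pi\delta_C$ is exact. Since $F$ is coexact, it suffices by the Lefschetz isomorphism to prove $\int_C\omega\wedge\gamma=0$ for harmonic 2-forms $\gamma$.

If $\gamma$ is even under $\tau$, the integrand is odd and $C$ is invariant, so the integral vanishes. If $\gamma$ is odd, it vanishes on $O$ and so is exact on every $O_s$. On the cylinder, $\omega=ds\wedge\alpha_s$ with each $\alpha_s$ closed. So the integral vanishes again. This proves (I). ∎

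## 5. Nilpotent ends and necks

We now superpose three circle fibrations over $\mathbb R\times T^3$.

### 5.1 Explicit closed forms

Use coordinates $t,x_1,x_2,x_3$. Let $V_i=1+u_i$ be harmonic functions of $(t,x_j,x_k)$. Let $\vartheta_i$ be scaled connection forms with
$$d\vartheta_i=-(\partial_tV_i\,dx_{jk}+\partial_jV_i\,dx_k\wedge dt+\partial_kV_i\,dt\wedge dx_j).$$
Consider
$$\begin{aligned}\varphi&=W\,dx_{123}-\sum U_i\,dx_i\wedge dt\wedge\vartheta_i-\sum dx_i\wedge\vartheta_{jk},\\ \xi&=dt\wedge\vartheta_{123}-\sum V_i\,dx_{jk}\wedge\vartheta_{jk}-\sum W_i\,dx_{jk}\wedge dt\wedge\vartheta_i .\end{aligned}$$
Differentiating shows that both forms are closed if
$$\partial_jU_i=\partial_jV_k,\quad\partial_kU_i=\partial_kV_j,\quad\partial_tW=\sum U_i\partial_tV_i,\quad\partial_iW_i=\partial_i(V_jV_k).\tag{5.1}$$
We use two choices of coefficients.

**(a)** $U_i=V_jV_k$ and $W=W_i=V_1V_2V_3$.

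This is the diagonal toric ansatz of [MS]. Here $\xi=\Theta(\varphi)$, with orthonormal coframe $(V_jV_k)^{1/2}dx_i$, $W^{1/2}dt$, $V_i^{-1/2}\vartheta_i$.

If all $V_i$ equal $V=1+mt$, then (5.1) holds. In that case $\varphi=m^2\varphi_N$, with $s=m^{-2/3}V$, $e^i=dx_i$ and $f^i=\vartheta_i/m$.

**(b)** $U_i=1+u_j+u_k$, $\ W=1+\sum u_i+\sum u_ju_k$, and $W_i=V_jV_k+u_i$.

Now (5.1) always holds. For bounded $u_i$, these coefficients differ from those in (a) by $O(\sum|u_ju_k|)$.

If $u_2=u_3=0$, the two choices agree. They give the Gibbons–Hawking forms of §3, with coframe $(e^i)=(-dx_1,\vartheta_2,\vartheta_3)$ and normal coordinates $(t,-x_3,x_2)$.

### 5.2 The manifold

Let $T^3=\mathbb R^3/\mathbb Z^3$. In the spirit of Joyce's orbifolds [J], define
$$\sigma_i:(t,x_i,x_j,x_k)\mapsto(-t,\ x_i,\ -x_j,\ \tfrac12-x_k).$$
These maps generate $\Gamma\cong\mathbb Z_2^3$. The subgroup $\Gamma_0\cong\mathbb Z_2^2$ preserving $t$ acts freely on $T^3$. The product $\sigma_1\sigma_2\sigma_3$ translates $T^3$ by $(\frac12,\frac12,\frac12)$.

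Each $\sigma_i$ fixes four circles, given by $t=0$, $x_j\in\{0,\frac12\}$ and $x_k\in\{\frac14,\frac34\}$. The group $\Gamma_0$ permutes these four simply transitively. All twelve circles are disjoint.

Let $h_i(t,x_j,x_k)$ be the $\Gamma$-invariant harmonic function on $\mathbb R\times T^2$ with a pole $-1/r$ at each of the four corresponding points. By Fourier expansion we can normalise it so that
$$h_i=8\pi|t|+O(e^{-2\pi|t|}).$$

Define a $\Gamma$-equivariant circle bundle as follows. Off the four $t$-lines through the poles it is trivial. There $\sigma_i$ inverts the circle, and $\sigma_j,\sigma_k$ act trivially on it. Along one line glue in $P_{-2}$ using $(*)$, and transport this to the other lines by $\Gamma_0$.

The curvature class of this bundle is $[-*dh_i]$. Indeed, the two classes agree on small spheres around the poles. By symmetry in $t$ they then agree on the tori $t=\pm1$, and these cycles generate $H_2$. Choose an equivariant connection $\theta_i$ with this curvature.

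Put $u_i=\varepsilon h_i$, $\vartheta_i=\varepsilon\theta_i$ and $m=8\pi\varepsilon$. Choice (b) gives closed $\Gamma$-invariant forms $\varphi',\xi'$ on the resulting $T^3$-bundle over the complement of the twelve circles. The group $\Gamma$ acts freely there, and we pass to the quotient.

**Filling in.** Near a circle fixed by $\sigma_1$, the second and third bundles are trivial. So $\vartheta_n=dz_n+O(\varepsilon)$ for $n=2,3$, with $z_n\in\mathbb R/2\pi\varepsilon\mathbb Z$. Also $u_2$, $u_3$ and $u_1-\varepsilon h_0$ are smooth and $O(\varepsilon)$. In a suitable gauge, so is $\vartheta_1-\vartheta_0$.

Thus (3.1) holds with $q=-2$, where $L$ is the flat torus with coordinates $x_1,z_2,z_3$. The forms are independent of $z_2,z_3$. We may therefore apply Lemma 3.1 with unit periods, and then restore the true periods by translation invariance.

Do the same for $\sigma_2$ and $\sigma_3$. This fills in three copies of $T^3\times X_{-2}$ and gives a manifold $M$ with one end.

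**The end.** For $t\ge1$ identify the fibres by parallel transport in $t$. Then $\theta_i$ converges exponentially to a connection $\theta_i^\infty$ with curvature $-8\pi\,dx_{jk}$. So the cross-section $\Sigma$ is the quotient by $\Gamma_0$ of a nilmanifold of $N$.

Let $\varphi_a$ and $\varphi_b$ be the forms (a) and (b) built from $u_i=mt$ and $\theta_i^\infty$. Both are closed. The difference $\varphi'-\varphi_b$ decays exponentially, and $\varphi_b-\varphi_a=O(\varepsilon^2t^2)$ for $0\le t\le\ell+1$. Hence $\varphi'-\varphi_a=d\eta$, where
$$\eta=-\int_t^\infty\partial_t\lrcorner\,(\varphi'-\varphi_b)\,dt+\int_0^t\partial_t\lrcorner\,(\varphi_b-\varphi_a)\,dt .$$
On $\ell\le t\le\ell+1$, the form $\eta$ and its derivatives are $\lesssim\varepsilon^2$. Cut $\eta$ off there, and treat $\xi'$ in the same way.

We obtain closed forms $\varphi,\xi$ on $M$, with $\varphi=m^2\varphi_N$ and $E=0$ for $t\ge\ell+1$. Let $r$ be the distance to the circles, truncated at $1$. Only one $u_i$ is singular along each circle, so on the rest of $M$,
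$$|E|\lesssim\frac{\varepsilon^2}{r+\varepsilon}.$$
The torus fibres have volume $O(\varepsilon^3)$. For $c\varepsilon\le R\le1$ it follows that
$$\int_{B(p,R)}|E|^2\lesssim\varepsilon^7R^2,\qquad\int_M|E|^2\lesssim\varepsilon^7.\tag{5.2}$$

### 5.3 Proof of Theorem B

Let $V=1+m|t|$, extended continuously over the cores. Take $a_p=c\varepsilon V^{-1/2}$ and $b_p=bV$, with $c,b$ small constants. These are small multiples of the sizes of the fibre and the base torus. Then (H1) holds.

At scale $b_p$ the metric is $(O(b)+o(1))$-close to $\mathbb R\times(T^2\times X_{-2})$ near the circles, and to a flat $\mathbb R^4\times T^3$ elsewhere. So (H2) holds with $k_p=1$ where $V\le2$, and with $k_p=4$ where $V>2$.

In the first region $\mu_p(R)\le C\varepsilon^{-13/2}R^{-1/2}$. In the second, $E$ vanishes on $Z_p(b_p)$ and $\mu_p(b_p)=(a_pb_p)^{-7/2}\le C\varepsilon^{-7/2}$. So $\mu\le C\varepsilon^{-13/2}$, and (5.2) gives $\|E\|\lesssim\varepsilon^{1/4}$.

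Fix a small $\varepsilon$. Theorem 2.1 gives a complete torsion-free structure $\tilde\varphi=\varphi+\chi$ with $\chi\in L^2$. Rescale it by $m^{-2}$.

**Asymptotics.** The cross-section at distance $\rho$ has diameter $O(\rho^{2/5})$ and volume proportional to $\rho^{3/5}$. This gives the volume growth. It also shows that a ball of radius $c\rho$ centred there has volume comparable to $\rho^{8/5}$.

Lift this ball to $(0,\infty)\times N$. Comparing volumes, each point has at most $C\rho^{7-8/5}$ preimages in the lifted ball. So the mean of $|\chi|^2$ over the lifted ball is $O(\rho^{-8/5})$. All these lifted balls are homothetic, and $E=0$ on them. Estimate (2.4) now gives $|\nabla^n\chi|=O(\rho^{-4/5-n})$.

**Holonomy.** The metric $g_N$ is analytic with holonomy $G_2$. So its curvature and finitely many covariant derivatives span $\mathfrak g_2$ at a point. The rescaled lifted metrics converge smoothly to $g_N$. Hence the holonomy algebra of $M$ has dimension at least $14$, and the holonomy is $G_2$.

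**Fundamental group.** Let $\tilde\Gamma$ be the group of lifts of $\Gamma$ to $\mathbb R^4$. Before filling, the fundamental group is an extension of $\tilde\Gamma$ by the group generated by the three circle fibres.

Since $X_{-2}$ is simply connected, the $i$-th filling kills the $i$-th circle. It also kills every lift of $\sigma_i$ with fixed points, since these lifts are all conjugate. Two such lifts with axes at distance $\frac12$ compose to a unit translation, so the lifts generate $\tilde\Gamma$. Thus $\pi_1(M)=1$. ∎

### 5.4 Proof of Theorem C

We join two copies of the approximate solution of §5.2 by a middle piece containing Taub–NUT fibres, as is done for K3 surfaces in [HSVZ].

**The middle piece.** Repeat §5.2 with parameters $\varepsilon'=\varepsilon^{6/5}$ and $m'=8\pi\varepsilon'$, making three changes.

- Replace each pole $-1/r$ by two poles $1/2r$, at $t=\pm1$ on the same line. Then $h_i=-8\pi|t|+O(e^{-2\pi|t|})$.
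- Take the bundle to be trivial off the rays $|t|\ge1$ of these lines, and glue in the dual of $P_{-2}$ along the rays.
- Fill in with $X_1$, $\Gamma$-equivariantly, and divide only by $\Gamma_0$.

Keep the region where $V=1-m'|t|\ge\frac12$. The estimates (5.2) hold with $\varepsilon'$ in place of $\varepsilon$. Near both boundary components the 3-form is $m'^2\varphi_N$, with $s=m'^{-2/3}V$.

**Matching.** Compare the cross-section at negative $t$ with that of §5.2. In both, the $i$-th bundle over $T^2$ is equivariantly trivial outside four discs permuted freely by $\Gamma_0$, and has relative degree $-1$ on each disc. So the bundles are equivariantly isomorphic.

The limiting connections then differ by a closed 1-form invariant under $\sigma_j\sigma_k$. This element acts by $-1$ on $H^1(T^2)$, so the form is exact and can be gauged away equivariantly. The other boundary component is isomorphic to this one by $\sigma_1$.

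Rescale the 3-form of the middle piece by $m'^{-2}$, and put $s_1=m'^{-2/3}$. Take two copies of the manifold of §5.2, with 3-form rescaled by $m^{-2}$, and truncate them at $s=s_1/2$. Attach one to each boundary component. Near the joins all the 3-forms equal $\varphi_N$.

The result is compact. It is simply connected by van Kampen's theorem: the two caps are simply connected, and $\pi_1(\Sigma)$ surjects onto the fundamental group of the middle piece.

**Perturbation.** In these units the scales of §5.3 become $a_p=cs^{-1/2}/8\pi$ and $b_p=bs$ on all three pieces. Take $k_p=1$ everywhere.

The first two terms of $\|E\|$ are local and scale invariant, so they tend to zero as before. For the third term,
$$\mu\le Cs_1^{11/4}\le C\varepsilon^{-11/5},\qquad\|E\|_{L^2}^2\lesssim\varepsilon^7m^{-14/3}+\varepsilon'^7m'^{-14/3}\lesssim\varepsilon^{7/3}.$$
Since $\frac73>\frac{11}5$, we have $\|E\|\to0$. Theorem 2.1 gives torsion-free structures with $\sup|\chi|\to0$. They have holonomy $G_2$, because the manifold is compact and simply connected.

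Finally, divide lengths by $\frac25s_1^{5/2}$. The cross-sections shrink to points, and so do the three regions where $\varphi\ne\varphi_N$. So the limit is $[-1,1]$. Over compact subsets of the two open subintervals $E=0$, and (2.4) on the universal cover gives smooth convergence to $g_N$. ∎
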